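# Large values of degree two L-functions and the sixth and eighth moments of the Riemann zeta-function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the Dedekind zeta-function of a quadratic field, the $L$-function of a cuspidal newform, or $\zeta^2$. We prove $\int_0^T|L(\frac12+it)|^4dt\ll T^{13/9+\varepsilon}$. The classical exponent is $3/2$. We also improve the best known bounds for the $p$-th moment of $\zeta$ for $4<p\le12$, and for the Piltz divisor problem for $d_5$. The new sixth moment exponent is $399/332=1.2018\ldots$

## 1. Introduction

Bruggeman and Motohashi [BM] found a spectral expansion for the fourth moment of $\zeta_{\mathbb Q(i)}$. They noted that it does not reveal the size of that moment, and raised this as a basic question, together with the eighth moment of $\zeta$. Both moments should be $O(T^{1+\varepsilon})$.

Write $\mathcal M_p(T)=\int_0^T|\zeta(\frac12+it)|^pdt$. The following was known.

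- The fourth moment and Heath-Brown's bound $\mathcal M_{12}\ll T^{2+\varepsilon}$ [HB1] give $\mathcal M_6\ll T^{5/4+\varepsilon}$ and $\mathcal M_8\ll T^{3/2+\varepsilon}$. The same holds for Dirichlet $L$-functions [J2], giving the exponent $3/2$ for the fourth moment of a quadratic Dedekind zeta-function.
- For holomorphic cusp forms the sixth moment is $O(T^{2+\varepsilon})$, by Jutila [J1] in level one and Pearce-Crump [PC] in general. This gives the exponent $3/2$ for the fourth moment. I know of no earlier improvement for any cusp form.
- De Faveri and Pandey [dFP] recently obtained a power saving in $\mathcal M_p$ for each $4<p\le12$. In particular $\mathcal M_6\ll T^{37/30+\varepsilon}$ and $\mathcal M_{12}\ll T^{2-520/445121+\varepsilon}$. Their argument rests on the short second moment of $\zeta$, which has no analogue for a cusp form.

**Theorem 1.** *Let $L(s)$ be the Dedekind zeta-function of a quadratic field, or one of the following:*

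- *(C) the $L$-function of a holomorphic or Maass cuspidal newform of any level and character;*
- *(E) $L(s,\chi)^2$ for a primitive Dirichlet character $\chi$, possibly trivial.*

*Then $\int_0^T|L(\frac12+it)|^pdt\ll_{L,\varepsilon}T^{e+\varepsilon}$ for*
$$(p,e)=\left(\tfrac{62}{21},\tfrac{25}{21}\right),\quad\left(\tfrac{66}{17},\tfrac{24}{17}\right),\quad(6,2).$$
*In particular*
$$\int_0^T|L(\tfrac12+it)|^3dt\ll T^{399/332+\varepsilon},\qquad\int_0^T|L(\tfrac12+it)|^4dt\ll T^{13/9+\varepsilon}.$$

The first two pairs are the main new result.

**Corollary 2.** *We have $\mathcal M_p\ll T^{1+(p-4)/10+\varepsilon}$ for $4\le p\le124/21$, and*
$$\mathcal M_6\ll T^{399/332+\varepsilon},\qquad\mathcal M_8\ll T^{13/9+\varepsilon},\qquad\mathcal M_{12}\ll T^{2-2/655+\varepsilon}.$$
*The error term in the asymptotic formula for $\sum_{n\le x}d_5(n)$ is $O(x^{6/11+\varepsilon})$.*

The last exponent improves Heath-Brown's $11/20$ [HB2]. The other comparisons are as follows.

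| Exponent | Classical | [dFP] | Here |
|---|---|---|---|
| Fourth moment for a cusp form | 1.5 | — | 1.4444… |
| $\mathcal M_6$ | 1.25 | 1.2333… | 1.2018… |
| $\mathcal M_{12}$ | 2 | 1.9988… | 1.9969… |
| $v$ such that the fourth moment bound is beaten for $\lvert\zeta\rvert>T^{v+\varepsilon}$ | 1/8 | 7/60 | 1/10 |

The main estimate of [dFP] bounds the number of 1-separated points in $[T,2T]$ with $|\zeta|\ge V$ by $T^{24/17+\varepsilon}V^{-128/17}$, for $T^{7/60}\le V\le T^{5/38}$. We obtain $T^{24/17+\varepsilon}V^{-132/17}$ for all $V$. The conjectured bounds $T^{1+\varepsilon}$ remain open.

**Method.** We write $L(\frac12+it)$ in terms of horocycle integrals. Duality and unfolding bound its sum over a set $W$ by a sum over matrices of size at most $M$, where $M$ is a free parameter. Each matrix gives an oscillatory bilinear form on $W\times W$. Estimating these trivially gives the pair $(6,2)$. However, their phases have the shape $xy+\eta\Psi(x,y)$ with $\Psi_{xxyy}\ne0$. This curvature forces cancellation unless $W$ is concentrated in short intervals, and a second unfolding disposes of the concentrated case.

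The use of thickened horocycles is in the spirit of Venkatesh [V]. Lemma 5 is an estimate of the type found by Iwaniec [Iw] and Jutila [J2]. Expanding a bilinear form into quadruples and applying stationary phase also occurs in [dFP], for different phases and together with an additive energy bound that we do not need. Section 4 borrows ideas from the fractal uncertainty principle [DZ] and the high–low method [GMW].

**Conventions.** Fix a small $\varepsilon>0$ and let $T$ be large. We write $A\lesssim B$ for $|A|\ll T^{C\varepsilon}B$, with $C$ absolute. The relation $A\asymp1$ includes $A>0$. *Negligible* means $O(T^{-A})$ with $A$ as large as we please. A *bump function* is smooth and supported in a fixed compact set, with each derivative bounded uniformly in all parameters.

## 2. Reduction to horocycle integrals

For a quadratic field $F$ we have $|\zeta_F(s)|\le|\zeta(s)|^2+|L(s,\chi_F)|^2$, so only (C) and (E) need be considered. Both classes are closed under conjugation of the coefficients, so we may work with $L(\frac12-it)$.

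**Theorem 3.** *Let $W\subset[T,2T]$ be 1-separated, with $R\ge1$ elements, and put*
$$M=\max\left\{(T/R^2)^{1/3},\ (T^9/R^{16})^{1/33},\ (T^6/R^{10})^{1/31}\right\}.$$
*Then $\sum_{t\in W}|L(\frac12-it)|\lesssim(RT/M)^{1/2}$.*

If $R>T^{3/5}$, then $M<1$ and this follows from the mean value theorem for Dirichlet polynomials. Otherwise we are in one of three cases:

- **Case 0:** $R^2M^3=T$ and $T^{1/9}\le M\le T^{1/3}$.
- **Case 1:** $R^{16}M^{33}=T^9$ and $T^{3/83}\le M\le T^{1/9}$.
- **Case 2:** $R^{10}M^{31}=T^6$ and $1\le M\le T^{3/83}$.

Throughout, put
$$\ell=(M/T)^{1/2},\qquad Y=T\ell,\qquad k=RM\ell\ge1.$$

### The automorphic function

In $G=\mathrm{SL}_2(\mathbb R)$ write
$$\mathbf n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad\mathbf a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad\bar{\mathbf n}(\sigma)=\begin{pmatrix}1&0\\\sigma&1\end{pmatrix}.$$
Let $L(s)=\sum a_L(n)n^{-s}$. There are a subgroup $\Gamma$ of finite index in $\mathrm{SL}_2(\mathbb Z)$ and a smooth function $\varphi$ on $\Gamma\backslash G$ with the following property. The function $x\mapsto\varphi(\mathbf n(x)\mathbf a(y))$ has period 1, and for $n\ge1$ its $n$-th Fourier coefficient is $a_L(n)n^{-1/2}\mathcal W(ny)$, with $\mathcal W$ smooth and not identically zero.

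In case (C), take the usual lift of the newform. It is bounded, as are all its derivatives.

In case (E), take $\varphi(g)=\sum_{j\bmod q}\bar\chi(j)E(\mathbf n(j/q)g)$, where $q$ is the modulus and $E$ is the completed Eisenstein series of level one at $s=\frac12$. At height $y\ge2$ in a cusp, $\varphi$ and each of its derivatives are $O(y^{1/2}\log y)$.

In both cases,
$$\int_{\text{height}\,\ll\,T^2}|\varphi(g)|^2dg\lesssim1.\tag{1}$$

For $T^\varepsilon\le N\le T^{1+\varepsilon}$ put $Z=T/N$ and $\varphi_Z(g)=\varphi(\mathbf a(Z)g)$. For bump functions $w,v$ on $(0,\infty)$ define
$$I(t)=T^{1/2}\iint\varphi_Z\big(\mathbf n(z)\mathbf a(r/T)\big)\,z^{-it}w(z)v(r)\,dz\,dr.\tag{2}$$

**Lemma 4.** *There is a family of $\lesssim1$ functions of the form (2) such that, for $t\in[T,2T]$,*
$$|L(\tfrac12-it)|\lesssim1+\sum_I\int_{|u|\le T^\varepsilon}|I(t+u)|\,du.$$

*Proof.* The approximate functional equation [IK, Theorem 5.3] and a partition of unity give this inequality with $I$ replaced by the sums
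$$D(t)=\sum_na_L(n)n^{-1/2+it}w_0(n/N).$$
The bump function $w_0$ may be supported as close to 1 as we like. We can therefore choose $v$ so that $\tilde v(u)=\int\mathcal W(ur)v(r)dr$ does not vanish on its support. Put $w_1=w_0/\tilde v$. The Fourier expansion and Poisson summation give
$$D(t)=\iint\varphi(\mathbf n(x)\mathbf a(r/N))\,v(r)\left(\int w_1(u/N)u^{it}e^{-2\pi iux}du\right)dx\,dr,$$
where $x$ runs over $\mathbb R$.

Set $x=Zz$. By stationary phase, the inner integral is $NT^{-1/2}z^{-it}w_2(z,t/T)$ times a unimodular function of $t$, with a negligible and rapidly decaying error. Here $w_2$ is a bump function supported in $z\asymp1$. Expanding $w_2$ in a Fourier series in its second variable finishes the proof. ∎

### Thickening

Matrices with positive lower right entry have coordinates
$$g=\mathbf n(z)\mathbf a(r/T)\bar{\mathbf n}(\sigma),\qquad dg=Tr^{-2}dz\,dr\,d\sigma.$$
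This Haar measure does not depend on $T$. If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then $\gamma g$ lies in this chart exactly when $j=cz+d>0$. Its coordinates are then
$$\left(\gamma z,\ \ r/j^2,\ \ \sigma+cr/(Tj)\right).\tag{3}$$

Fix a real bump function $\omega$ with $\int\omega=1$ and sufficiently many vanishing moments. For $0<\varsigma\le T^{-\varepsilon}$ put
$$\psi(g)=w(z)v(r)r^2\,\varsigma^{-1}\omega(\sigma/\varsigma).$$
On the support of $\psi$, the point $\mathbf a(Z)g\cdot i$ has imaginary part $\asymp1/N$, so it has height $\ll T^2$ in every cusp. Taylor's formula in $\sigma$ gives, up to a negligible error,
$$I(t)=T^{-1/2}\int_G\varphi_Z(g)z^{-it}\psi(g)\,dg.\tag{4}$$

The function $\varphi_Z$ is invariant under $\Gamma_Z=\mathbf a(Z)^{-1}\Gamma\mathbf a(Z)$. Elements of this group have $a,d\in\mathbb Z$, $b\in Z^{-1}\mathbb Z$ and $c\in Z\mathbb Z$.

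Call $\gamma\in\Gamma_Z$ *relevant* if $\psi(g)\psi(\gamma g)\ne0$ for some $g$. Then $z,\gamma z,j\asymp1$ and $|c|\ll T\varsigma$. Since $a-c\,\gamma z=1/j$, we also have $|a|,|d|\ll1+|c|$. Fix a large constant $C_0$. There are three kinds of relevant matrices.

1. *Translations:* $\gamma z=z+\theta$, with $\theta\in Z^{-1}\mathbb Z$ and $\theta\ll1$.
2. *Small matrices:* $0<|c|\le C_0$. There are $\lesssim1$ of these, because $Z\ge T^{-\varepsilon}$.
3. *Large matrices:* $|c|>C_0$. Here $a/c\asymp1$ and $-d/c\asymp1$. Each $c$ allows $O(|c|)$ values of $d$. Each $(c,d)$ allows $O(1+Z)$ matrices, since $a$ is determined modulo $c/Z$.

## 3. Non-concentration

**Lemma 5.** *Let $\Omega\subset[T,2T]$ be a union of $Q\le T^{1/2}M^{-3/2}$ intervals of length at most $Y$. If $W\subset\Omega$ is 1-separated, then $\sum_{t\in W}|L(\frac12-it)|^2\lesssim T/M$.*

*Proof.* Each of $QY$, $(QT)^{2/3}$ and $TQ^{1/2}Y^{-1/2}$ is at most $T/M$.

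**Case (E).** Jutila [J2, Theorem 3] (see also [MRT, §2]) proved that
$$\sum_{i\le Q}\int_{t_i}^{t_i+T_0}|L(\tfrac12+it,\chi)|^4dt\ll_{\chi,\varepsilon}T^\varepsilon\big(QT_0+(QT)^{2/3}\big)$$
for $T^{1/2+\varepsilon}\ll T_0\ll T^{2/3}$ and $T_0$-separated points $t_i\in[T,2T]$. Apply this with $T_0=\min(YT^\varepsilon,T^{2/3})$, together with the standard inequality
$$|L(\tfrac12+it,\chi)|^4\lesssim1+\int_{|u|\le T^\varepsilon}|L(\tfrac12+it+iu,\chi)|^4du.$$

**Case (C).** Write $\hat\varrho(s)=\int\varrho(t)e^{-its}dt$. Take $\varrho\ge0$ to be a sum of $O(Q)$ separated Schwartz functions of width $Y$, such that $\varrho\ge1$ on $\Omega+[-Y,Y]$ and $\hat\varrho$ is supported in $[-1/Y,1/Y]$. Then $\|\varrho\|_1+\|\varrho\|_2^2\ll QY$. By Lemma 4 it suffices to prove
$$\int\varrho|I|^2\lesssim\|\varrho\|_1+(T/Y)\|\varrho\|_2.\tag{5}$$

Let $\delta_0=T^\varepsilon/\min(N,T)$. Decompose $\varrho=\varrho_0+\sum_\delta\varrho_\delta$ smoothly. Here $\hat\varrho_0$ is supported on $|s|\ll\delta_0$, and $\hat\varrho_\delta$ on $|s|\asymp\delta$, for dyadic $\delta_0\le\delta\ll1/Y$. All pieces are negligible away from $t\asymp T$.

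Insert the Fourier expansion into (2) and apply stationary phase in $z$. For $t\asymp T$ this gives
$$|I(t)|=\Big|\sum_na_L(n)n^{-1/2+it}w_3(n/N,t/T)\Big|$$
up to a negligible error, where $w_3$ is a bump function. By the mean value theorem and the Rankin–Selberg bound, $|I|^2$ has mean value $\lesssim1$ on intervals of length $1/\delta_0$. Hence $\int\varrho_0|I|^2\lesssim\|\varrho\|_1$.

For the other pieces, use (4) with $\varsigma=T^{-\varepsilon}$. Up to a negligible error,
$$\int\varrho_\delta|I|^2=\frac1T\iint\varphi_Z(g_1)\overline{\varphi_Z(g_2)}\,\Xi(g_1,g_2)\,dg_1dg_2,\qquad\Xi=\hat\varrho_\delta\Big(\log\frac{z_1}{z_2}\Big)\psi(g_1)\overline{\psi(g_2)}.$$
On the support of $\Xi$ we have $\|g_1^{-1}g_2\|\ll T\delta$. The image of this support modulo the diagonal action of $\Gamma_Z$ therefore has volume $O((T\delta)^2)$. Since $\varphi$ is bounded, folding, Cauchy–Schwarz and unfolding give
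$$\Big|\int\varrho_\delta|I|^2\Big|\ll\delta\Big(\sum_{\gamma\in\Gamma_Z}|\langle\Xi\circ\gamma,\Xi\rangle|\Big)^{1/2}.\tag{6}$$
The identity and the small matrices contribute $\lesssim\|\Xi\|_2^2\lesssim T^2\|\varrho\|_2^2$ to the sum. We claim that all other terms are negligible.

Put $z=e^s$ and $\tau(s)=\log\gamma z$. Between $z_1$ and $z_2$ we have $z,\gamma z,j\asymp1$ and $\tau'\asymp1$. A calculation gives
$$(1/\tau')'=j\,(a-d\,\gamma z/z).$$
For a large matrix, $a$ and $-d$ have the same sign. Thus $|\tau''|\asymp|c|$ and $\tau^{(i)}\ll|c|^{i-1}$. For a translation, $|\tau''|\asymp|\theta|$ and $\tau^{(i)}\ll|\theta|$ for $i\ge2$.

In $\langle\Xi\circ\gamma,\Xi\rangle$, fix $u=\log(z_1/z_2)$ and the variables $r_i,\sigma_i$. Write the first factor $\hat\varrho_\delta$ as an integral over $t\asymp T$, and integrate in $s=\log z_1$. The phase is $-t(\tau(s)-\tau(s-u))$. By (3), each differentiation of the amplitude costs $O(1+|c|)$. So each integration by parts saves a factor $T\delta$ for a large matrix, and $T\delta|\theta|\ge N\delta$ for a nontrivial translation. Both are at least $T^\varepsilon$, which proves the claim.

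Thus (6) is $\lesssim T\delta\|\varrho\|_2$. Summing over $\delta$ proves (5). ∎

## 4. The bilinear estimate

Let $1\le H\ll M$ and $T/M\ll\lambda\ll T/H$. A kernel is *admissible* with these parameters if
$$K(t,t')=\alpha(t)\beta(t')A(x,y)e^{\pm i\lambda\Phi(x,y)},\qquad\Phi(x,y)=xy+\eta\Psi(x,y),$$
where $|\alpha|=|\beta|=1$ and the following hold.

- The maps $x=x(t)$ and $y=y(t')$ are diffeomorphisms from intervals of length $\asymp\lambda H$ onto bounded intervals. Their first derivatives have size $\asymp(\lambda H)^{-1}$, and their $i$-th derivatives are $O_i((\lambda H)^{-i})$.
- $A$ is a bump function supported in the resulting rectangle, and $K$ vanishes elsewhere.
- On a fixed convex neighbourhood of the rectangle, $\Psi$ is real, has bounded derivatives, and satisfies $|\Psi_{xxyy}|\gg1$.
- $\eta\asymp H^{-2}$, and $\eta$ is sufficiently small in terms of the bounds for $\Psi$.

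Put $\rho=RM^2$. Call a 1-separated set $W\subset[T/2,3T]$ *regular* if:

- $|W|\le R$, and each interval of length $Y$ contains $O(k)$ points of $W$;
- in Case 2, there is an $m\ge1$ such that $W$ is covered by $O(R/m)$ intervals of length $T/\rho$, and every interval of that length contains $O(m)$ points of $W$.

**Proposition 6.** *Let $W$ be regular, $K$ admissible and $|b_{t'}|\le1$. Then $f(t)=\sum_{t'\in W}b_{t'}K(t,t')$ satisfies*
$$\int_{W+[-H,H]}|f(t)|^2dt\lesssim TR/M^2.$$

In Case 0 the trivial bound $O(HR^3)$ suffices. For the other cases we may discard $\alpha$, absorb $\beta$ into $b$, and take the plus sign. Curvature enters only through the next lemma.

**Lemma 7.** *Let $1/\lambda\le h\le T^{-1/10}$. Let $\mathcal P$ be a set of $O(T^2)$ pairs $(y_1,y_2)$ with $h\le y_2-y_1<2h$. For bump functions $A_{y_1,y_2}$ supported in the $x$-interval, put*
$$S(x)=\sum_{\mathcal P}A_{y_1,y_2}(x)e^{i\lambda(\Phi(x,y_1)-\Phi(x,y_2))}.$$
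*Then*
$$\|S\|_2^2+(\lambda h)^{-2}\|S'\|_2^2\lesssim\sum\big(1+\eta\lambda h|y_1-y_3|\big)^{-1/2}.$$
*The sum is over $(y_1,y_2),(y_3,y_4)\in\mathcal P$ satisfying, for a suitable constant $C$,*
$$|y_1-y_2-y_3+y_4|\le C\eta h|y_1-y_3|+T^\varepsilon/\lambda.\tag{7}$$

*Proof.* The function $S'/(\lambda h)$ has the same form as $S$, so we treat only $S$. Expanding the square gives integrals with phase $\lambda\Theta$, where
$$\Theta(x)=\Phi(x,y_1)-\Phi(x,y_2)-\Phi(x,y_3)+\Phi(x,y_4).$$
Put $\Delta=y_1-y_2-y_3+y_4$ and $\delta=|y_1-y_3|$. In the terms involving $\Psi$, replace $y_4$ by $y_2+y_3-y_1$, at a cost $O(|\Delta|)$. The resulting second difference is $(y_2-y_1)(y_3-y_1)$ times an average of $\Psi_{yy}$. Hence
$$\Theta'=\Delta+O\big(\eta(h\delta+|\Delta|)\big),\qquad\Theta^{(i)}\ll\eta(h\delta+|\Delta|)\quad(i\ge2),$$
and $|\Theta''|\ge c_1\eta h\delta-O(\eta|\Delta|)$ for some constant $c_1>0$.

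If (7) fails, then $|\Theta'|\gg|\Delta|$, and integration by parts shows that the integral is negligible. If (7) holds and $\eta\lambda h\delta\ge T^\varepsilon$, then $|\Delta|\le(C+1)\eta h\delta$. As $\eta$ is small, $|\Theta''|\gg\eta h\delta$, and the second derivative test applies. In the remaining case we use the trivial bound. ∎

### Proof of Proposition 6 in Case 1

Put $R_0=R/k=1/(M\ell)$. Since $M\le T^{1/9}$, we have $\ell\le M^{-4}$ and $R_0\ge M^3$.

List $W$ in increasing order and sort the indices into residue classes modulo a large multiple of $\lceil k\rceil$. This splits $W$ into $O(k)$ sets, each $Y$-separated and of size $O(R_0)$. Their images under $x$ or $y$ are $\gg\ell$-separated. It suffices to prove, for any two such separated sets $\mathcal X,\mathcal Y$ of size $O(R_0)$, that
$$\Sigma:=\sum_{x\in\mathcal X}\Big|\sum_{y\in\mathcal Y}b_yA(x,y)e^{i\lambda\Phi(x,y)}\Big|^2\lesssim R_0^2\,\frac MH\,\ell^{-3/4}.\tag{8}$$
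Indeed, applying (8) to the pieces of $W+u$ and of $W$ costs a factor $O(k^3)$. Integrating over $|u|\le H$ then gives
$$k^3R_0^2M\ell^{-3/4}=R^3M^2\ell^{1/4}=TR/M^2.$$

Set
$$N_1=HR_0^{1/2}/M,\qquad N_2=MN_1.$$
Then $1\le N_1\le N_2\ll R_0$ and $N_1N_2=H^2\ell R_0^2$.

Split $\mathcal Y$ into $O(R_0/N_1)$ *blocks* of consecutive points, each with at most $N_1$ points and diameter at most $N_1/R_0=N_2\ell$. Separately, split $\mathcal Y$ into $O(R_0/N_2)$ *groups*, each with at most $N_2$ points and diameter at most $N_2/R_0$. Cauchy–Schwarz over the blocks gives
$$\Sigma\ll\frac{R_0}{N_1}\Big(R_0^2+\sum_h\sum_{\mathcal G}\sum_{x\in\mathcal X}|S_{h,\mathcal G}(x)|\Big).\tag{9}$$
Here $h$ is dyadic with $\ell\ll h\le N_2\ell$. The sum $S_{h,\mathcal G}$ is as in Lemma 7, taken over pairs in a common block with $y_1$ in the group $\mathcal G$. The first term of (9) is $R_0^2(M/\ell)^{1/2}/H$, which is acceptable.

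Fix $S=S_{h,\mathcal G}$. It involves at most $N_1N_2$ pairs. The right side of (7) is $\lesssim\ell$, so $y_1,y_2,y_3$ leave $\lesssim1$ choices for $y_4$. We claim that the number of possible $y_3$ with $0<|y_3-y_1|\le\delta$ is
$$\ll(N_1N_2\delta/h)^{1/2}.$$
Each such $y_3$ lies in a block of diameter at least $h$, and only $O(1+\delta/h)$ of these blocks meet $[y_1-\delta,y_1+\delta]$. For $\delta\ge h$ the count is therefore $\ll\min(N_2,N_1\delta/h)$. For $\delta<h$ it is $\ll\min(N_1,\delta/\ell)$, and $1/\ell\le N_2/h$. Taking geometric means proves the claim.

Summing dyadically in $\delta$, Lemma 7 gives
$$\|S\|_2^2+(\lambda h)^{-2}\|S'\|_2^2\lesssim N_1N_2\Big(1+\frac{H(N_1N_2)^{1/2}}{h\lambda^{1/2}}\Big).$$
The Sobolev–Gallagher inequality gives $\sum_{\mathcal X}|S|^2\ll\ell^{-1}\|S\|_2^2+\|S\|_2\|S'\|_2$. Since $\lambda h\gg1/\ell$, we obtain
$$\sum_{x\in\mathcal X}|S(x)|^2\lesssim N_1N_2\big(\lambda N_2\ell+H(N_1N_2\lambda)^{1/2}\big).$$
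By Cauchy–Schwarz in $x$, the square of the second term of (9) is
$$\lesssim\frac{R_0^5}{N_1N_2}\big(\lambda N_2\ell+H(N_1N_2\lambda)^{1/2}\big)=R_0^4\Big(\frac{\lambda(M\ell)^{1/2}}H+\frac{\lambda^{1/2}}{\ell^{1/2}}\Big).$$
Finally $\lambda\ll M/(H\ell^2)$ and $H\ll M$, so this is $\ll R_0^4(M/H)^2\ell^{-3/2}$. This proves (8). ∎

### Proof of Proposition 6 in Case 2

Here $\rho=T^{3/5}M^{-11/10}$. Put
$$B=\frac{\rho M}T,\qquad B'=\frac{M^{1/2}H^2}{\rho B}.$$
Since $M\le T^{3/83}$, we have
$$B'\ll T^{-1/5}M^{37/10}\le1,\qquad B'B^{1/2}\ge T^{-2/5}M^{33/20}\ge M\ell.\tag{10}$$
In particular $RB'\ge k\ge1$. Also $H\le T/\rho$.

By regularity there is a function $g\ge0$, with $g\ge1$ on $W+[-H,H]$ and $\hat g$ supported in $[-\rho/T,\rho/T]$, such that
$$\|g\|_1+\|g\|_2^2\ll\frac{RT}{m\rho}.$$
Expand $\int g|f|^2$ as a sum over pairs $(y_1,y_2)$.

There are $O(Rm)$ pairs with $|y_1-y_2|\le1/\rho$. They contribute $O(R^2T/\rho)=O(TR/M^2)$.

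For any pair, the $t$-derivative of the phase has size $\asymp|y_1-y_2|/H$. If $|y_1-y_2|$ exceeds a large multiple of $B$, this dominates all frequencies of $g$. Such pairs are negligible, by integration by parts.

For the remaining pairs, split the points $y$ into $O(1/B')$ groups, each with at most $RB'$ points and diameter at most $B'$. For dyadic $1/\rho\le h\ll B$, let $S_{h,\mathcal G}$ be the sum in Lemma 7 over all pairs with $y_1\in\mathcal G$. Since $|dt/dx|\ll T$, the remaining contribution is
$$\ll\|g\|_2\,T^{1/2}\sum_h\sum_{\mathcal G}\|S_{h,\mathcal G}\|_2.\tag{11}$$

A $y$-interval of length $\delta$ contains $O(RM(\ell+\delta))$ points. Since $\ell^2=B/\rho\le hB$, the number of pairs in $S_{h,\mathcal G}$ is
$$\ll RB'\cdot RM(hB)^{1/2}.\tag{12}$$

Fix $(y_1,y_2)$. If $|y_1-y_3|\le\delta$, then (7) and regularity leave
$$\ll m(1+\rho\eta h\delta)\ll m(1+M^{1/2}\delta/B')$$
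choices for $y_4$. By (10), there are $O(mk)$ choices of $(y_3,y_4)$ with $|y_1-y_3|\le\ell$. For $\ell\le\delta\le B'$, the number with $|y_1-y_3|\le\delta$ is
$$\ll m\min(RB',RM\delta)\,(1+M^{1/2}\delta/B')\ll mR(B'M\delta)^{1/2}.$$
Also $\eta\lambda B'\gg M^{1/2}B^{-2}$. The sum over $(y_3,y_4)$ in Lemma 7 is therefore
$$\lesssim m\Big(k+\frac{R(B'M)^{1/2}}{(\eta\lambda h)^{1/2}}\Big)\ll mRB'M^{1/4}Bh^{-1/2},$$
where (10) was used to absorb $k$. Multiplying by (12) gives
$$\|S_{h,\mathcal G}\|_2^2\lesssim mR^3B'^2M^{5/4}B^{3/2}.$$
In (11) the factors $m$ and $B'$ now cancel, leaving
$$\lesssim TR^2\rho^{-1/2}M^{5/8}B^{3/4}=TR\cdot R^{5/4}M^{15/8}T^{-3/4}=TR/M^2.\qquad∎$$

## 5. Proof of Theorem 3

Partition $[T,2T]$ into intervals of length $Y$, the last possibly shorter. At most $R/k=T^{1/2}M^{-3/2}$ of them contain more than $k$ points of $W$. Lemma 5 and Cauchy–Schwarz handle the points in those intervals.

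The other points form $O(\log T)$ regular sets. In Case 2 these are obtained by sorting the intervals of a grid of mesh $T/\rho$ according to the dyadic size of the number of remaining points they contain. Regularity survives translation by $|u|\le T^\varepsilon$, and $RM\le T$. By Lemma 4, it remains to show that
$$\Big(\sum_{t\in W}|I(t)|\Big)^2\lesssim RT/M\quad\text{for every regular }W.\tag{13}$$

### Unfolding

Choose $|b_t|=1$ with $b_tI(t)=|I(t)|$, and put $P(z)=\sum_{t\in W}b_tz^{-it}$. Since $W$ is 1-separated,
$$\int_0^\infty\frac{|P(z)|^2}{(1+|\log z|)^2}\frac{dz}z\ll R.\tag{14}$$

Apply (4) with $\varsigma=M'/T$, where $M'$ is chosen below. Fold the integral to $\Gamma_Z\backslash G$, apply Cauchy–Schwarz and (1), and unfold. Up to a negligible error, (3) gives
$$\Big(\sum_{t\in W}|I(t)|\Big)^2\lesssim\frac T{M'}\sum_{\gamma\in\Gamma_Z}|J_\gamma|,\qquad J_\gamma=\int P(\gamma z)\overline{P(z)}\,\psi_\gamma(z)\,dz.\tag{15}$$
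Here $\psi_\gamma(z)=w(\gamma z)\overline{w(z)}\,\kappa(cz+d,c/M')$, and
$$\kappa(j,u)=j^{-4}\iint v(r/j^2)\overline{v(r)}\,r^2\omega(\sigma+ur/j)\omega(\sigma)\,d\sigma\,dr$$
for $j>0$, with $\kappa=0$ otherwise. Thus $\kappa$ is a bump function supported in $j\asymp1$ and $|u|<C_1$, for some constant $C_1\ge1$.

Choose $M'=\max(M,Z/C_1)$, so that $\varsigma\le T^{-\varepsilon}$. Terms with $c\ne0$ can occur only when $M'=M$, and then $|c|\ll M$. To prove (13), we must show that
$$\sum_\gamma|J_\gamma|\lesssim RM'/M.\tag{16}$$
By (14), every $J_\gamma$ is $O(R)$. This disposes of the small matrices.

For a large matrix put $H=|c|$ and $z_\gamma=-d/c$. For a translation put $H=z_\gamma=1$. Fix a real Schwartz function $\vartheta$ which is at least 1 on a sufficiently large interval about 0, and whose Fourier transform is supported in $[-1,1]$. Then $\vartheta_\gamma(z)=\vartheta(H\log(z/z_\gamma))$ is at least 1 on the support of $\psi_\gamma$.

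The function $P\vartheta_\gamma$ is a superposition of the characters $z^{-it}$ with $t\in W+[-H,H]$. Plancherel's theorem therefore gives
$$|J_\gamma|^2\ll\|P\vartheta_\gamma\|_{L^2(dz/z)}^2\int_{W+[-H,H]}\Big|\sum_{t'\in W}b_{t'}K_\gamma(t,t')\Big|^2dt,\tag{17}$$
where
$$K_\gamma(t,t')=\int z^{it}(\gamma z)^{-it'}\frac{\psi_\gamma(z)}{\vartheta_\gamma(z)}\,dz.$$
We may insert a smooth cutoff to $t,t'\asymp T$ in $K_\gamma$.

### Large matrices

Put $\mu=\operatorname{sgn}(c)|ad|^{-1/2}$, so that $|\mu|\asymp1/H$. Substitute $cz+d=|d/a|^{1/2}\xi$. Then
$$z=-\frac dc(1+\mu\xi),\qquad\gamma z=\frac ac(1-\mu/\xi).$$
The amplitude becomes a bump function supported in $\xi\asymp1$, and $|dz/d\xi|\asymp1/H$.

Write $t=Tx^2$ and $t'=Ty^2$. Apart from terms depending only on $t$ or only on $t'$, the phase is $T\mu$ times
$$x^2\xi+\frac{y^2}\xi+\frac\mu2\Big(\frac{y^2}{\xi^2}-x^2\xi^2\Big)+\frac{\mu^2}3\Big(x^2\xi^3+\frac{y^2}{\xi^3}\Big)+O(\mu^3).$$
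The error terms here and below may be differentiated. There is one critical point, $\xi=y/x+O(\mu)$, and it is nondegenerate. The critical value is
$$2xy+\frac\mu2(x^2-y^2)+\mu^2\left(\frac13\Big(\frac{y^3}x+\frac{x^3}y\Big)-\frac{(xy+x^3/y)^2}{4x^3/y}\right)+O(\mu^3).$$
The second term can be absorbed into $\alpha$ and $\beta$. The rest equals $2(xy+\mu^2\Psi)$, where
$$\Psi=\frac1{24}\Big(\frac{y^3}x+\frac{x^3}y\Big)-\frac{xy}4+O(\mu),\qquad\Psi_{xxyy}=\frac12\Big(\frac y{x^3}+\frac x{y^3}\Big)+O(\mu).$$
Take $C_0$ large. By stationary phase, $K_\gamma$ is $(TH)^{-1/2}$ times an admissible kernel with $\lambda=2T|\mu|$ and $\eta=\mu^2$, up to a negligible error. Proposition 6 and (17) give
$$|J_\gamma|\lesssim\|P\vartheta_\gamma\|\,(R/H)^{1/2}M^{-1}.$$

For fixed $c$, there are $O(H)$ points $z_\gamma$. They are $\asymp1$ and $1/H$-separated, so (14) gives $\sum_d\|P\vartheta_\gamma\|^2\ll R$. By Cauchy–Schwarz, each $c$ contributes $\lesssim(1+Z)R/M$ to (16). There are $O(M/Z)$ nonzero values of $c$, and $Z\ge T^{-\varepsilon}$. Thus the large matrices contribute $\lesssim R$.

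### Translations

Suppose that $|\theta|\ge1/M$. The phase is now $t\log z-t'\log(z+\theta)$. The integral is negligible unless $(t'-t)/\theta\asymp T$. The critical point is $z=\theta t/(t'-t)$, where the second derivative has size $\asymp T|\theta|$.

By stationary phase, $K_\gamma$ is $(T|\theta|)^{-1/2}$ times a kernel whose amplitude is smooth on the scale $T|\theta|$ and whose phase is
$$t\log t-t'\log t'+(t'-t)\log\frac{t'-t}\theta.$$

Fix a small constant $\epsilon_0$. Use a smooth partition of unity into squares of side a small multiple of $\epsilon_0T|\theta|$. We need $O(1/|\theta|)$ squares, and each $t$ lies in the projection of $O(1)$ of them. On the square with centre $(t_0,t_0')$, put $\lambda_0=t_0'-t_0$ and define $x,y$ by
$$t=t_0+\lambda_0(1-e^{-\epsilon_0x}),\qquad t'=t_0'+\lambda_0(e^{\epsilon_0y}-1).$$
The mixed derivative $\partial_x\partial_y$ of the phase is
$$\frac{-\lambda_0\epsilon_0^2}{1+(e^{\epsilon_0x}-1)(1-e^{-\epsilon_0y})}=-\lambda_0\epsilon_0^2\big(1-\epsilon_0^2xy+O(\epsilon_0^3)\big).$$
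Up to functions of one variable, the phase is therefore $-\lambda_0\epsilon_0^2(xy+\epsilon_0^2\Psi)$, with $\Psi_{xxyy}=-1+O(\epsilon_0)$. So each piece is admissible, with $H=1$ and $\lambda\asymp T|\theta|$.

Proposition 6, (14) and (17) give
$$|J_\gamma|^2\lesssim R\cdot\frac1{T|\theta|}\cdot\frac1{|\theta|}\cdot\frac{TR}{M^2}=\Big(\frac R{M\theta}\Big)^2.$$
Using the trivial bound for $|\theta|<1/M$, all translations together contribute
$$\lesssim R\sum_{\theta\in Z^{-1}\mathbb Z,\ \theta\ll1}\min\Big(1,\frac1{M|\theta|}\Big)\lesssim R(1+Z/M)\ll RM'/M.$$
This proves (16), and hence Theorem 3. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Suppose that $|L(\frac12+it)|\ge V$ at $R$ points of $[T,2T]$ that are 1-separated. Theorem 3 gives $RV^2\lesssim T/M$. The three terms defining $M$ yield
$$R\lesssim\min\left\{T^2V^{-6},\ T^{24/17}V^{-66/17},\ T^{25/21}V^{-62/21}\right\}.\tag{18}$$
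Dyadic summation over $V$ and $T$ gives the three pairs in Theorem 1. Hölder's inequality gives the third and fourth moments, since
$$\frac{25}{21}+\frac1{21}\cdot\frac{79}{332}=\frac{399}{332},\qquad\frac{24}{17}+\frac2{17}\cdot\frac5{18}=\frac{13}9.$$

Taking $L=\zeta^2$ gives the bounds for $\mathcal M_6$ and $\mathcal M_8$. Interpolating between $\mathcal M_4$ and $\mathcal M_{124/21}$ gives the first assertion of Corollary 2.

For the twelfth moment, let $R$ count 1-separated points with $|\zeta(\frac12+it)|\ge V$. By [Iv, Theorem 8.2], every exponent pair $(\kappa_0,\lambda_0)$ with $\kappa_0>0$ gives
$$R\lesssim TV^{-6}+T^{(\kappa_0+\lambda_0)/\kappa_0}V^{-2(1+2\kappa_0+2\lambda_0)/\kappa_0}.$$
Take the van der Corput pair $BA^4B(0,1)=(\frac{13}{31},\frac{16}{31})$. With Bourgain's bound $V\lesssim T^{13/84}$ [Bo], this gives
$$RV^{12}\lesssim T^{27/14}+T^{29/13}V^{-22/13}.$$
On the other hand, (18) gives $RV^{12}\lesssim T^{24/17}V^{72/17}$. Use the first estimate for $V\ge T^{181/1310}$ and the second otherwise. In both ranges $RV^{12}\lesssim T^{1308/655}$, which proves the bound for $\mathcal M_{12}$.

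Finally, apply the truncated Perron formula to $\zeta^5$ and move the contour to the critical line. Use Weyl's bound on the horizontal segments and $\mathcal M_5\ll T^{11/10+\varepsilon}$ on the vertical one. The error term for $\sum_{n\le x}d_5(n)$ is then $\ll x^\varepsilon(x/T+x^{1/2}T^{1/10})$. The choice $T=x^{5/11}$ gives $O(x^{6/11+\varepsilon})$. ∎
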